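\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Model Case}

\begin{document}

\title[The Minkowski inequality in closed manifolds]{THE MINKOWSKI INEQUALITY FOR CLOSED MANIFOLDS WITH POSITIVE RICCI CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Minkowski inequality for smooth domains in closed Riemannian manifolds with a positive lower Ricci bound, in every dimension. It bounds the total mean curvature from below in terms of the least enclosing area and the volume of the manifold. The proof also gives a P\'olya--Szeg\H{o} inequality, and a Minkowski inequality for closed manifolds with non-negative Ricci curvature. Nontrivial equality occurs only in the round sphere.
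\end{abstract}

\maketitle

\section{Introduction and Main Results}

Sharp geometric inequalities under a lower Ricci bound tend to come in pairs. One version holds on non-compact manifolds with $\Ric\ge0$ and involves the asymptotic volume ratio. The other holds on closed manifolds with $\Ric\ge ng$ and involves the total volume. For the isoperimetric inequality these are the theorems of Brendle \cite{Br} and of L\'evy--Gromov \cite{Gr}. For the Willmore inequality they are those of Agostiniani--Fogagnolo--Mazzieri \cite{AFM1} and of Heintze--Karcher \cite{HK}. For the Minkowski inequality, as far as we know, only the non-compact version has been available.

In Euclidean space, Minkowski's lower bound for total mean curvature was extended to star-shaped mean-convex domains by Guan and Li \cite{GL}. It was extended to outward minimizing domains by Huisken and by Freire and Schwartz \cite{FS}, using the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI}. A version for all smooth domains, with the least enclosing area in place of the boundary area, appears in \cite{AFM2}. Benatti, Fogagnolo and Mazzieri \cite{BFM} proved this version on complete manifolds with $\Ric\ge0$ and Euclidean volume growth.

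The sharp results that we know of in positive curvature concern the round sphere. Makowski and Scheuer \cite{MS} treated convex hypersurfaces of $\mathbb S^{n+1}$; see \cite{Na} for $n=2$ and its history. Chen and Ma \cite{CM} recently treated all smooth domains in an open hemisphere of $\mathbb S^3$. These proofs use the geometry of the sphere. The method of \cite{BFM} uses a potential that decays at infinity, and a closed manifold has none.

Our argument rests on one smooth elliptic equation. It needs neither convexity nor a restriction on the dimension.

\begin{defn}
Throughout, $(M^{n+1},g)$ is a closed connected manifold of volume $V$, with $n\ge2$. A \emph{domain} is a nonempty open set $\Omega\subset M$, not necessarily connected, with smooth boundary $\Sigma$. Its outward normal is $\nu$, its mean curvature is $H=\dv_\Sigma\nu$, and
$$m=m(\Omega)=\frac1n\int_\Sigma H_+\,d\sigma,\qquad H_+=\max(H,0).$$
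For $|\Omega|\le v<V$, the \emph{least enclosing area} of $\Omega$ is
$$A_v(\Omega)=\inf\{P(E): E\supset\Omega,\ |E|\le v\},$$
where $P$ denotes perimeter. We call $\Omega$ \emph{outward minimizing} if $A_{V/2}(\Omega)=|\Sigma|$, and \emph{strictly} so if $\Omega$ is the only minimizer.
\end{defn}

Some bound on the volume of $E$ is needed, since $P(M)=0$. We write $\omega_k=|\mathbb S^k|$. The capacity $\Capa_v$ and the isoperimetric profile $I$ are defined in Section 2.

\begin{thm}\label{one}
Assume $\Ric\ge ng$, and set $\theta=V/\omega_{n+1}$. Let $\Omega$ be a domain with $|\Omega|\le V/2$, and let $A=A_{V/2}(\Omega)$.
\begin{itemize}
\item[(a)] Minkowski inequality:
$$m^2\ \ge\ (\theta\omega_n)^{\frac2n}A^{\frac{2(n-1)}n}-A^2 .$$
If $M$ has diameter $D$, then $\theta\omega_n$ may be replaced by the number $V/\big(2\int_0^{D/2}\cos^nt\,dt\big)\ge\theta\omega_n$.
\item[(b)] P\'olya--Szeg\H{o} inequality: suppose $A<\theta\omega_n$. Define $0<r<R\le\pi/2$ by $\cot r=m/A$ and $A\sin^nR=\theta\omega_n\sin^nr$. Then
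$$\Capa_{V/2}(\Omega)\le\frac{A}{\sin^nr}\left(\int_r^R\frac{d\rho}{\sin^n\rho}\right)^{-1}.$$
\item[(c)] Rigidity: geodesic balls of radius less than $\pi/2$ in the unit sphere give equality in (a) and (b). Conversely, if $A<\theta\omega_n$ and equality holds in the displayed inequality of (a), then $(M,g)$ is the unit sphere. If moreover $\Omega$ is strictly outward minimizing and $H>0$, then $\Omega$ is a geodesic ball.
\end{itemize}
\end{thm}

\begin{remark}
With $r$ as in (b), part (a) says that $A\ge\theta\omega_n\sin^nr$. So an outward minimizing boundary has at least $\theta$ times the area of the geodesic sphere in $\mathbb S^{n+1}$ with the same \emph{average} mean curvature. This is also why $R$ is well defined.
\end{remark}

\begin{thm}\label{two}
Assume $\Ric\ge0$. Let $\Omega$ be a domain, let $|\Omega|<v<V$, and let $A=A_v(\Omega)$. Then
$$m\ \ge\ A^{\frac{n-1}n}\ \frac{I(v)^{\frac{n+1}n}-A^{\frac{n+1}n}}{(n+1)(v-|\Omega|)} .$$
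For $v=V/2$ one may replace $I(v)$ by $V/D$, where $D$ is the diameter of $M$.
\end{thm}

Both results follow from Theorem \ref{main} below. Part (a) of Theorem \ref{one} is the compact counterpart of the theorem of \cite{BFM}. It contains the inequality of \cite{MS} for smooth convex bodies in an open hemisphere. For outward minimizing domains it strengthens the Heintze--Karcher inequality (see Section 5 for both statements).

As in \cite{BFM}, the area that appears is the least enclosing area, and we identify the extremal domain only when it is strictly outward minimizing and strictly mean-convex. We make no claim about replacing $A$ by $|\Sigma|$ for general domains.

\section{Preliminaries}

We use the basic theory of sets of finite perimeter \cite{Ma}. Inclusions between such sets are understood up to null sets. The isoperimetric profile is
$$I(v)=\inf\{P(E):|E|=v\}.$$
It is lower semicontinuous, by compactness in $BV$.

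We need the following form of the L\'evy--Gromov inequality, due to Gallot \cite{Ga} (see also \cite{BBG,Mi}). If $M$ has diameter $D$, then
\begin{equation}\label{gallot}
I(V/2)\ge\frac{V}{2\int_0^{D/2}\cos^nt\,dt}\quad\text{if }\Ric\ge ng,\qquad I(V/2)\ge\frac VD\quad\text{if }\Ric\ge0 .
\end{equation}
In the first case $D\le\pi$, and for $D=\pi$ the lower bound equals $\theta\omega_n$.

\begin{defn}
For $|\Omega|\le v<V$, the \emph{capacity} of $\Omega$ within volume $v$ is
$$\Capa_v(\Omega)=\inf\Big\{\int_M|\nabla f|^2: f\text{ Lipschitz},\ f=1\text{ on }\Omega,\ |\{f\ne0\}|\le v\Big\}.$$
\end{defn}

\begin{lemma}\label{hull}
There is a set $F\supset\Omega$ with $|F|\le v$ and $P(F)=A_v(\Omega)>0$. If $A_v(\Omega)<I(v)$, then $|F|<v$. Moreover, $P(E\cup F)\le P(E)$ for every set $E\supset\Omega$ of finite perimeter.
\end{lemma}

\begin{proof}
A minimizer $F$ exists by compactness in $BV$. Its perimeter is positive because $0<|F|<V$ and $M$ is connected. If $|F|=v$, then $P(F)\ge I(v)$. Finally, $E\cap F$ is a competitor for $A_v(\Omega)$, so
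$$P(E\cup F)\le P(E)+P(F)-P(E\cap F)\le P(E).\qedhere$$
\end{proof}

Every smooth vector field $X$ satisfies the Bochner identity
\begin{equation}\label{boch}
\dv\big((\dv X)X-\nabla_XX\big)=(\dv X)^2-\tr(\nabla X\circ\nabla X)-\Ric(X,X).
\end{equation}
We apply it to a regularized unit normal of the level sets of a smooth function $u$. For $\eps>0$ put
$$W=\sqrt{|\nabla u|^2+\eps^2},\qquad X=\frac{\nabla u}W,\qquad \varrho=\frac\eps W,\qquad B=\langle X,\nabla u\rangle,\qquad G=\mathrm{Id}-X\otimes X .$$
Then $|X|^2+\varrho^2=1$ and $B=W|X|^2=W-\eps^2/W$. It follows that
\begin{equation}\label{elem}
B\le|\nabla u|\le B+\eps,\qquad \varrho B\le\eps,\qquad B\le B|X|+\eps .
\end{equation}

\begin{lemma}\label{point}
With this notation:
\begin{itemize}
\item[(i)] $\nabla_XX=W^{-1}G\nabla W$ and $\langle\nabla_XX,\nabla u\rangle=-\eps X(\varrho)$.
\item[(ii)] $\tr(\nabla X\circ\nabla X)\ge\frac1{n+1}(\dv X)^2$. At points where $\dv X=B$,
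$$\tr(\nabla X\circ\nabla X)\ge\frac{B^2}n+\frac{2\eps}nX(\varrho).$$
\item[(iii)] If $u=0$ on $\Sigma$, then along $\Sigma$
$$\dv X=\langle X,\nu\rangle H+\frac{\varrho^2}W\nabla^2u(\nu,\nu),\qquad \big\langle(\dv X)X-\nabla_XX,\nu\big\rangle=|X|^2H .$$
\end{itemize}
\end{lemma}

\begin{proof}
We have $\nabla W=\nabla^2u(X,\cdot)$ and $\nabla X=W^{-1}G\circ\nabla^2u$. This gives the first formula in (i). The second follows from $\langle\nabla_XX,\nabla u\rangle=\frac W2X(|X|^2)=-W\varrho X(\varrho)$.

For (ii), note that $\nabla X$ is conjugate to the symmetric endomorphism $S=W^{-1}G^{1/2}\,\nabla^2u\,G^{1/2}$. This proves the first inequality. Now choose a unit vector $e$ with $X=|X|e$, and put
$$k=S(e,e)=\frac{\varrho^2}W\nabla^2u(e,e).$$
Then $Bk=\varrho^2\nabla^2u(X,X)=\varrho^2X(W)=-\eps X(\varrho)$. If $\tr S=B$, we obtain
$$\tr S^2\ge k^2+\frac{(B-k)^2}n\ge\frac{B^2}n-\frac2nBk .$$

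For (iii), observe that $X=\langle X,\nu\rangle\nu$ along $\Sigma$. Hence $\dv X=\langle X,\nu\rangle H+\langle\nabla_\nu X,\nu\rangle$, and both formulas follow.
\end{proof}

\section{Model Case and Main Theorem}

From now on $p=\frac{n-1}n$ and $\Ric\ge n\kappa g$, with $\kappa\in\{0,1\}$.

\begin{ex}
Let $\Sigma_t$ be a smooth solution of inverse mean curvature flow. Let $A(t)$ be its area and $nm(t)$ its total mean curvature. Write $\mathring{\mathrm{II}}$ for the trace-free second fundamental form. Then
$$A'=A,\qquad nm'=p\,nm-\int_{\Sigma_t}\frac{|\mathring{\mathrm{II}}|^2+\Ric(\nu,\nu)}H\,d\sigma .$$
Therefore the quantity
\begin{equation}\label{Q}
Q=m^2A^{-2p}+\kappa A^{2/n}
\end{equation}
satisfies
\begin{equation}\label{smooth}
Q'\le-\frac2nA^{-2p}\left[m\int_{\Sigma_t}\frac{|\mathring{\mathrm{II}}|^2}H\,d\sigma+\kappa\Big(\int_{\Sigma_t}H\,d\sigma\int_{\Sigma_t}\frac{d\sigma}H-A^2\Big)\right]\le0 .
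\end{equation}
In the unit sphere this is the monotonicity behind \cite{MS}. The geodesic sphere of radius $\rho$ has $A=\omega_n\sin^n\rho$ and $m=A\cot\rho$, so $Q\equiv\omega_n^{2/n}$. The flow ends at the equator, where it encloses half the volume.

This suggests running the flow in $M$ until it encloses half the volume. At that time the area would be at least $I(V/2)$, and we would get $Q\ge\kappa I(V/2)^{2/n}$.
\end{ex}

The difficulty is to produce such a flow. On a closed manifold the weak flow of \cite{HI} can jump over the whole complement of $\Omega$ at once. One can impose an outer obstacle \cite{Xu}, but \eqref{smooth} does not apply to the part of the hypersurface that sticks to it, and no suitable obstacle is known in advance.

We instead add an absorption term to an elliptic regularization of the flow. The term is supported on a superlevel set of the solution, and the level is fixed by a volume condition. In this way the equation chooses its own outer region.

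\begin{thm}\label{main}
Let $\Ric\ge n\kappa g$ with $\kappa\in\{0,1\}$. Let $\Omega$ be a domain with $|\Omega|\le v<V$, and suppose that $A=A_v(\Omega)$ is less than $I=I(v)$. Define $Q$ by \eqref{Q}, with $m=m(\Omega)$, and set
$$h(s)=\sqrt{Qs^{-2/n}-\kappa}.$$
Then:
\begin{itemize}
\item[(I)] $Q>\kappa s^{2/n}$ for all $s\in[A,I)$. In particular $Q\ge\kappa I^{2/n}$.
\item[(II)] (Volume estimate.)
$$\int_A^I\frac{ds}{n\,h(s)}\le v-|\Omega| .$$
\item[(III)] (Capacity estimate.)
$$\Capa_v(\Omega)\le\left(\int_A^I\frac{ds}{n\,s^2h(s)}\right)^{-1}.$$
\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{main}}

Let $F$ be given by Lemma \ref{hull}, so that $P(F)=A$ and $|F|<v$. Put
$$N=M\setminus\Omega,\qquad L=\log(I/A)>0.$$
Let $\delta\in(0,1)$ satisfy $\delta^2<v-|F|$, and set $\eps=\delta^2$. We will let $\delta\to0$. The symbol $o(1)$ denotes quantities that tend to zero with $\delta$.

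Choose smooth functions $\zeta:M\to[0,1]$ and $\chi:\mathbb R\to[0,1]$ such that
$$\int_M|\zeta-\mathbf 1_{M\setminus F}|\le\delta^2,\qquad \chi'\ge0,\qquad \chi=0\text{ on }(-\infty,0],\qquad \chi=1\text{ on }[\delta,\infty).$$
Note that $\int_N\zeta\ge V-|F|-\delta^2>V-v$.

\begin{lemma}\label{exist}
There are a number $T>-\delta$ and a smooth function $u\ge0$ on $N$ such that, with $q=\zeta\,\chi(u-T)$,
\begin{equation}\label{pde}
\dv X=B-\delta^{-1}q\ \text{ in }N,\qquad u=0\ \text{ on }\Sigma,\qquad \int_Nq=V-v .
\end{equation}
\end{lemma}

The proof is in the Appendix. On $\{u\le T\}$ we have $q=0$, and the equation reads $\dv X=B$. This is a variant of the regularization in \cite{HI} of the level set equation $\dv(\nabla u/|\nabla u|)=|\nabla u|$.

Extend $u$ by zero to $\Omega$, and put $E_t=\{u<t\}$ for $t>0$. Since $0\le q\le1$, the last condition in \eqref{pde} gives $|\{u>T\}\cap N|\ge V-v$. Hence
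\begin{equation}\label{vol}
|E_t|\le v\qquad\text{for }0<t\le T .
\end{equation}

The equation has a conservation law. The field $Z=e^{-u}X$ satisfies $\dv Z=-\delta^{-1}e^{-u}q$, and so
\begin{equation}\label{b}
b:=\int_\Sigma\langle X,\nu\rangle\,d\sigma=\delta^{-1}\int_Ne^{-u}q .
\end{equation}
Let $\varphi\ge0$ be a bounded, piecewise continuous function with compact support in $[0,\infty)$, and put $\Psi(\tau)=\int_\tau^\infty\varphi(t)e^t\,dt$. Integrating $\dv(\Psi(u)Z)$ over $N$ gives
$$\int_N\varphi(u)B=b\,\Psi(0)-\delta^{-1}\int_N\Psi(u)e^{-u}q .$$
Therefore
\begin{equation}\label{flux}
\int_N\varphi(u)B\le b\int_0^\infty\varphi(t)e^t\,dt,\qquad\text{with equality if }\varphi=0\text{ on }(T,\infty).
\end{equation}
Together with \eqref{elem} and the coarea formula, this yields
\begin{equation}\label{per}
\frac1\delta\int_{t_0}^{t_0+\delta}P(E_t)\,dt\le b\,e^{t_0+\delta}+\delta V\qquad\text{for every }t_0\ge0 .
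\end{equation}

The next lemma shows that the approximate flow starts with area $A$ and lasts until its area reaches $I$.

\begin{lemma}\label{time}
As $\delta\to0$, we have $b\to A$ and $\liminf T\ge L$.
\end{lemma}

\begin{proof}
Since $|Z|<1$ on $N$, we can extend $Z$ smoothly to $M$ with $|Z|\le1$. Then $\int_\Omega\dv Z=b$ and $\int_F\dv Z\le P(F)$. Consequently
\begin{equation}\label{bup}
b\le P(F)+\delta^{-1}\int_{F\setminus\Omega}e^{-u}q\le A+\delta^{-1}\int_F\zeta\le A+\delta .
\end{equation}

We claim next that $be^T\ge I-o(1)$. We may assume $be^T<I$. Then \eqref{b} gives
$$\int_{N\cap\{u<T+2\delta\}}q\le\delta\,b\,e^{T+2\delta}\le e^2I\delta .$$
Let $t\in[T+\delta,T+2\delta]$, and note that $t>0$. On $\{u\ge t\}$ we have $q=\zeta$. Hence $\int_{\{u\ge t\}}\zeta$ differs from $V-v$ by at most $e^2I\delta$. It also differs from $|M\setminus(E_t\cup F)|$ by at most $\delta^2$.

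Thus $|E_t\cup F|=v+o(1)$, uniformly for $t$ in this interval. By Lemma \ref{hull} and the lower semicontinuity of the profile,
$$P(E_t)\ge P(E_t\cup F)\ge I-o(1)$$
for almost every such $t$. The claim now follows from \eqref{per} with $t_0=T+\delta$. Combined with \eqref{bup}, it gives $\liminf T\ge L$.

In particular $T>\delta$ when $\delta$ is small. By \eqref{vol}, the sets $E_t$ with $0<t<\delta$ are then competitors for $A_v(\Omega)$, so $P(E_t)\ge A$. Applying \eqref{per} with $t_0=0$ gives $b\ge A-o(1)$.
\end{proof}

We turn to the monotonicity. As in the Euclidean argument of \cite{FS}, we express it by testing the evolution of total mean curvature against functions of $u$.

\begin{lemma}\label{mono}
Fix $\varphi\in C_c^\infty([0,L))$ with $\varphi\ge0$. As $\delta\to0$,
$$n\kappa\int_N\varphi(u)|X|^2-\int_N(\varphi'+p\varphi)(u)\,B^2\le nm\,\varphi(0)+o(1).$$
\end{lemma}

\begin{proof}
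For small $\delta$ the support of $\varphi$ lies in $[0,T)$, by Lemma \ref{time}. So $\dv X=B$ on the support of $\varphi(u)$. Multiply \eqref{boch} by $\varphi(u)$ and integrate by parts. By Lemma \ref{point}(i) and (iii),
\begin{multline*}
\int_N\varphi(u)\big(B^2-\tr(\nabla X\circ\nabla X)-\Ric(X,X)\big)+\int_N\varphi'(u)\big(B^2+\eps X(\varrho)\big)\\
=-\varphi(0)\int_\Sigma|X|^2H\,d\sigma\ \ge\ -nm\,\varphi(0).
\end{multline*}
By Lemma \ref{point}(ii), the expression multiplying $\varphi(u)$ is at most
$$pB^2-\frac{2\eps}nX(\varrho)-n\kappa|X|^2 .$$
This proves the stated inequality, with error term $\eps\int_N\psi(u)X(\varrho)$, where $\psi=\varphi'-\frac2n\varphi$. A second integration by parts gives
$$\eps\int_N\psi(u)X(\varrho)=-\eps\,\psi(0)\int_\Sigma\varrho\langle X,\nu\rangle\,d\sigma-\eps\int_N(\psi+\psi')(u)\,\varrho B .$$
By \eqref{elem}, this is at most $C(\varphi)\,\eps\,(|\Sigma|+V)$ in absolute value.
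\end{proof}

We now pass to the limit. No convergence of the functions $u$ is needed, only convergence of two measures on the line.

Let $\mu_\delta$ and $\lambda_\delta$ be the push-forwards under $u:N\to[0,\infty)$ of the measures $B^2\,dV_g$ and $|X|^2\,dV_g$. By \eqref{vol}, $\lambda_\delta([0,T))\le v-|\Omega|$. The measures $\mu_\delta$ are uniformly bounded on each interval $[0,L']$ with $L'<L$. To see this, apply Lemma \ref{mono} to $\varphi=e^{-pt}\xi$, where $\xi\in C_c^\infty([0,L))$ is non-increasing and $\xi'=-1$ on $[0,L']$.

Along a sequence $\delta\to0$, the two families therefore converge weakly to Radon measures $\mu$ and $\lambda$ on $[0,L)$. For every non-negative $\xi\in C_c^\infty([0,L))$, these satisfy
\begin{gather}
\lambda([0,L))\le v-|\Omega|,\label{L1}\\
n\kappa\int\xi e^{-pt}\,d\lambda-\int\xi'e^{-pt}\,d\mu\le nm\,\xi(0),\label{L2}\\
\Big(A\int\xi e^t\,dt\Big)^2\le\int\xi\,d\mu\int\xi\,d\lambda .\label{L3}
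\end{gather}
Here \eqref{L2} is Lemma \ref{mono} for $\varphi=e^{-pt}\xi$. For \eqref{L3}, use the equality case of \eqref{flux}, the bound $B\le B|X|+\eps$, the Cauchy--Schwarz inequality and $b\to A$.

\begin{proof}[{\bf Proof of (I)}]
By \eqref{L2}, we have $(e^{-pt}\mu)'\le-n\kappa e^{-pt}\lambda\le0$ in the sense of distributions on $(0,L)$. Hence $\mu=e^{pt}y(t)\,dt$ on $(0,L)$, with $y\ge0$ non-increasing.

To control the initial value, take a non-increasing $\xi_1\in C_c^\infty([0,1))$ with $\xi_1(0)=1$ and $\xi_1'(0)=-1$. Insert $\xi(t)=\xi_1(t/\tau)$ in \eqref{L2}. This gives
$$\frac{\mu(\{0\})}\tau+y(\tau)\le nm\qquad\text{for }0<\tau<L.$$
Thus $\mu(\{0\})=0$ and $y(0+)\le nm$.

Let $\ell(t)$ be the density of the absolutely continuous part of $\lambda$. Applying Lebesgue's differentiation theorem to \eqref{L2} and \eqref{L3}, we find for almost every $t$ that
\begin{equation}\label{ae}
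y'\le-n\kappa e^{-pt}\ell,\qquad A^2e^{2t}\le e^{pt}y\,\ell .
\end{equation}
The second inequality and the monotonicity of $y$ show that $y>0$ on $(0,L)$. Together the two inequalities give $(y^2)'\le-2n\kappa A^2e^{2t/n}$ almost everywhere. Since $y^2$ is non-increasing, we may integrate:
$$0<y(t)^2\le n^2m^2-n^2\kappa A^2(e^{2t/n}-1).$$
In terms of $s=Ae^t\in(A,I)$, this reads
$$0<\big(e^{pt}y\big)^2\le n^2s^{2p}\big(Q-\kappa s^{2/n}\big).$$
This proves (I). It also gives the bound
\begin{equation}\label{w}
e^{pt}y(t)\le w(t):=n\,s\,h(s),\qquad s=Ae^t.
\end{equation}
\end{proof}

\begin{proof}[{\bf Proof of (II)}]
By \eqref{ae} and \eqref{w}, we have $\ell\ge s^2/w$ almost everywhere. Since $dt=ds/s$, inequality \eqref{L1} gives
$$v-|\Omega|\ge\int_0^L\ell\,dt\ge\int_A^I\frac{ds}{n\,h(s)} .\qedhere$$
\end{proof}

\begin{proof}[{\bf Proof of (III)}]
Following \cite{BM,FS}, we use test functions that are constant on the level sets of $u$. Let $\Phi\in C_c^\infty([0,L))$ with $\Phi(0)=1$. For small $\delta$, the function $f=\Phi(u)$ is admissible for $\Capa_v(\Omega)$, by \eqref{vol} and Lemma \ref{time}. By \eqref{elem} and \eqref{flux},
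$$\int_M|\nabla f|^2\le\int_N\Phi'(u)^2(B+\eps)^2=\int(\Phi')^2\,d\mu_\delta+o(1).$$
Passing to the limit and using \eqref{w}, we get $\Capa_v(\Omega)\le\int_0^L(\Phi')^2w\,dt$.

Now choose $\Phi'=-c\,\xi/w$, where $\xi\in C_c^\infty([0,L))$ takes values in $[0,1]$ and $c^{-1}=\int\xi/w\,dt$. This gives $\Capa_v(\Omega)\le c$. Letting $\xi$ increase to $1$ proves (III).
\end{proof}

\section{Applications of the Main Theorem}

\begin{proof}[{\bf Proof of part (a) of Theorem \ref{one}}]
Take $\kappa=1$ and $v=V/2$. If $A<I$, then $Q\ge I^{2/n}$ by Theorem \ref{main}(I). If $A\ge I$, the same inequality is immediate from \eqref{Q}. In both cases
\begin{equation}\label{strong}
m^2\ge I(V/2)^{2/n}A^{2p}-A^2 ,
\end{equation}
and \eqref{gallot} completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of part (b) of Theorem \ref{one}}]
By the definition of $r$, we have $Q^{n/2}=A/\sin^nr$. Since $I\ge\theta\omega_n$, we may replace $I$ by $\theta\omega_n$ in Theorem \ref{main}(III). Substitute $s=Q^{n/2}\sin^n\rho$, which maps $[r,R]$ onto $[A,\theta\omega_n]$. Then $h(s)=\cot\rho$ and $ds/(ns^2h)=d\rho/s$, and the result follows.
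\end{proof}

\begin{proof}[{\bf Proof of part (c) of Theorem \ref{one}}]
A geodesic ball of radius $r<\pi/2$ in the unit sphere is outward minimizing, by the spherical isoperimetric inequality. It has $Q=\omega_n^{2/n}$ and $R=\pi/2$, so equality holds in (a). By symmetrization, its capacity $\Capa_{V/2}$ equals its capacity relative to the concentric hemisphere. This is equality in (b).

Conversely, suppose $A<\theta\omega_n$ and $Q=(\theta\omega_n)^{2/n}$. Then \eqref{strong} and \eqref{gallot} force $D=\pi$. By Cheng's maximal diameter theorem \cite{Ch}, $M$ is the unit sphere.

Suppose in addition that $\Omega$ is strictly outward minimizing and $H>0$. Let $\Omega_\tau\supset\Omega$, $0\le\tau\le\tau_0$, be bounded by the normal graph of $\tau/H$ over $\Sigma$. For small $\tau_0$ these boundaries foliate a collar and have positive mean curvature, and $|\Omega_{\tau_0}|<V/2$.

We claim that $\Omega_\tau$ is outward minimizing for small $\tau$. Let $F_\tau$ attain $A_{V/2}(\Omega_\tau)$. Since $P(F_\tau)\le|\partial\Omega_\tau|$, every $L^1$ limit of the sets $F_\tau$ as $\tau\to0$ attains $A_{V/2}(\Omega)$. Hence $F_\tau\to\Omega$ in $L^1$.

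Removing a ball disjoint from $\Omega_\tau$ cannot decrease $P(F_\tau)$. The usual density estimate therefore gives $|F_\tau\cap B_\rho(x)|\ge c\rho^{n+1}$ for small balls disjoint from $\Omega_\tau$ and centered at density points of $F_\tau$. It follows that $F_\tau\subset\Omega_{\tau_0/2}$ for small $\tau$. The unit normal field of the foliation has positive divergence. Applying the divergence theorem to it on $F_\tau\setminus\Omega_\tau$ gives $P(F_\tau)\ge|\partial\Omega_\tau|$, which proves the claim.

By part (a), $Q(\Omega_\tau)\ge Q(\Omega)$ for small $\tau$. The derivative of $Q(\Omega_\tau)$ at $\tau=0$ obeys \eqref{smooth}, so the bracket in \eqref{smooth} vanishes. Thus $\Sigma$ is totally umbilic with constant positive mean curvature, and $\Omega$ is a union of $j$ disjoint geodesic balls of equal radius. Then $Q=(j\omega_n)^{2/n}$, so $j=1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{two}}]
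There is nothing to prove if $A\ge I(v)$. Otherwise apply Theorem \ref{main}(II) with $\kappa=0$, where $h(s)=mA^{-p}s^{-1/n}$. The last statement follows from \eqref{gallot}.
\end{proof}

\begin{remark}
Theorem \ref{two} is sharp. In a flat torus, take $v$ so small that round balls are isoperimetric for all volumes up to $v$. Then every round ball of volume less than $v$ gives equality.
\end{remark}

\begin{remark}
For an outward minimizing domain, Theorem \ref{one}(a) reads
$$|\Sigma|\Big(1+\frac{\overline H^2}{n^2}\Big)^{n/2}\ge\theta\omega_n,\qquad \overline H=\frac1{|\Sigma|}\int_\Sigma H_+\,d\sigma .$$
By Jensen's inequality this implies the Heintze--Karcher bound
$$\int_\Sigma\Big(1+\frac{H^2}{n^2}\Big)^{n/2}d\sigma\ge\theta\omega_n$$
for such domains. The improvement is that the $L^1$ norm of $H$ replaces an $L^n$-type norm.
\end{remark}

\begin{remark}
Let $\Omega$ be a smooth convex body whose closure lies in an open hemisphere of $\mathbb S^{n+1}$. We check that Theorem \ref{one}(a) holds with $|\Sigma|$ in place of $A$, which is the inequality of \cite{MS}. If $A\ge\omega_n$, then $|\Sigma|\ge\omega_n$ and the inequality is trivial.

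Otherwise a minimizer $F$ has $|F|<V/2$. Away from $\overline\Omega$, its boundary is then a stable minimal hypersurface, with a singular set of dimension at most $n-7$. Let $e$ be a unit vector and $c>0$ with $\overline\Omega\subset\{x\cdot e<-c\}$, and put $f=(x\cdot e+c)_+$. Stability and stationarity give
$$n\int_{\partial F}f^2\le\int_{\partial F}|\nabla^{\partial F}f|^2=n\int_{\partial F}f^2-nc\int_{\partial F}f .$$
So $\partial F$ misses the cap $\{x\cdot e>-c\}$. This cap has more than half the volume, so $F$ misses it as well. Varying $e$ shows that $F=\Omega$, and hence $A=|\Sigma|$.
\end{remark}

\bigskip
{\it Appendix.} Here we prove Lemma \ref{exist}. The parameters $\delta$ and $\eps$ are fixed throughout. Since $M$ is connected, every component of $N$ meets $\Sigma$.

\medskip
(i) {\it The absorption term.} Let $f\in C^1(N)$. The function $T\mapsto\int_N\zeta\chi(f-T)$ is continuous and non-increasing. It equals $\int_N\zeta>V-v$ for $T\le\min f-\delta$, and it vanishes for $T\ge\max f$. So it takes the value $V-v$ at some $T\in(\min f-\delta,\max f)$.

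The function $q[f]=\zeta\chi(f-T)$ does not depend on the choice of such a $T$, because two choices give ordered functions with equal integrals. By passing to subsequences along which $T$ converges, we see that $f\mapsto q[f]$ is continuous from $C^1(N)$ to itself.

\medskip
(ii) {\it The fixed point problem.} For $f\in C^{1,\alpha}(N)$, let $\mathcal Tf$ be the unique solution $u\in C^{2,\alpha}(N)$ of the linear problem
$$\tr(G_f\circ\nabla^2u)-\langle\nabla f,\nabla u\rangle=-\delta^{-1}W_f\,q[f]\ \text{ in }N,\qquad u=0\ \text{ on }\Sigma .$$
Here $G_f$ and $W_f$ are formed from $f$. By Schauder theory, $\mathcal T$ is a continuous compact map of $C^{1,\alpha}(N)$ into itself.

If $u=\tau\mathcal Tu$ with $\tau\in[0,1]$, then $u\ge0$ by the maximum principle, and
\begin{equation}\label{tau}
\dv X=B-z,\qquad z=\tau\delta^{-1}\zeta\chi(u-T),
\end{equation}
for a constant $T>-\delta$. Such a function $u$ is smooth, by elliptic regularity.

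By the Leray--Schauder theorem \cite[Theorem 11.3]{GT}, it suffices to bound these functions in $C^{1,\alpha}$. For this it is enough to bound $|\nabla u|$ independently of $\tau$ and $\alpha$. Indeed, such a bound controls $u$ and makes \eqref{tau} a uniformly elliptic equation in divergence form with bounded right-hand side. Then \cite[Theorem 13.2]{GT} gives a $C^{1,\beta}$ bound for some $\beta>0$, and we take $\alpha=\beta$.

\medskip
(iii) {\it The gradient bound.} Let $x_0$ be a maximum point of $|\nabla u|$ on $N$. We may assume $\nabla u(x_0)\neq0$.

Suppose first that $x_0\in\Sigma$. Since $u\ge0$, we have $\nabla u=|\nabla u|\nu$ at $x_0$. Hence $\nabla^2u(\nu,\nu)=\partial_\nu|\nabla u|\le0$ there. By \eqref{elem}, \eqref{tau} and Lemma \ref{point}(iii),
$$|\nabla u|-\eps\le B=\dv X+z\le\max_\Sigma H_++\delta^{-1}\qquad\text{at }x_0 .$$

Suppose now that $x_0$ is an interior point. At $x_0$ we have $\nabla W=0$, $\nabla B=0$ and $\nabla^2W\le0$. Lemma \ref{point}(i) then gives
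$$\dv(\nabla_XX)=W^{-1}\tr(G\circ\nabla^2W)\le0 .$$
Using \eqref{boch}, Lemma \ref{point}(ii) and $\Ric\ge0$, we obtain at $x_0$
$$\frac{(B-z)^2}{n+1}\le\dv(\nabla_XX)-X(\dv X)\le X(z)\le C(1+|\nabla u|),$$
where $C$ depends only on $\delta$, $\zeta$ and $\chi$. Since $B\ge|\nabla u|-\eps$ and $0\le z\le\delta^{-1}$, this bounds $|\nabla u(x_0)|$.

Hence $\mathcal T$ has a fixed point, and this fixed point solves \eqref{pde}. \qed

\end{document}
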